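\documentclass[final]{siamltex}

\usepackage{amsmath}
\usepackage{amssymb}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Cl}{\mathcal{C}}
\newcommand{\Id}{{\rm Id}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}

\title{Existence theory for quantum Euler Korteweg equations\\ with arbitrary data of finite energy\\ and application to gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the Euler Korteweg equations with quantum capillarity, set on a torus of dimension $d\geq2$, have a global weak solution with nonincreasing energy for every initial datum of finite energy. Vacuum and vorticity are allowed, and the datum need not come from a wave function. The pressure is $\rho^\gamma$, with any $\gamma>1$ if $d=2$ and $1<\gamma\leq2$ if $d=3$, so that the Gross Pitaevskii law is included. For $1<\gamma\leq 1+2/d$, the result holds in every dimension $d\geq 2$ and also without capillarity, that is for isentropic gas dynamics and shallow water flows. We take the gradient of the density as an additional unknown, which makes the energy and the momentum flux convex. We then show that a limit of approximate solutions either is a weak solution for a short time, or can be replaced by a subsolution with the same datum and strictly less energy at all positive times. In the second case, convex integration provides a weak solution.
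\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{WEAK SOLUTIONS FOR QUANTUM FLUIDS}{}

\section{Introduction}

Superfluids, Bose Einstein condensates and dense electron gases are commonly described as inviscid fluids whose energy depends on the gradient of the density. The corresponding model is the Euler Korteweg system with capillary coefficient $\kappa(\rho)=\hbar^2/(4\rho)$, also called quantum hydrodynamics:
\begin{equation}\label{EK}
\begin{array}{l}
\displaystyle \partial_t\rho+\dv m=0,\\[1mm]
\displaystyle \partial_t m+\dv\Big(\frac{m\otimes m}{\rho}\Big)+\nabla P(\rho)=\frac{\hbar^2}{2}\,\rho\nabla\Big(\frac{\Delta\sqrt\rho}{\sqrt\rho}\Big).
\end{array}
\end{equation}
Here $\rho\geq0$ is the density, $m=\rho u$ the momentum, $\hbar\geq0$ a constant and $P(\rho)=\rho^\gamma$ with $\gamma>1$. We work on $\T=\mathbb{R}^d/\mathbb{Z}^d$ with $d\geq2$. Smooth solutions $U=(\rho,m)$ conserve the energy
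\begin{equation}\label{energy}
\En(U)=\int_{\T}\frac{|m|^2}{2\rho}+\frac{\hbar^2}{2}|\nabla\sqrt\rho|^2+F(\rho)\,dx,\qquad F(\rho)=\frac{\rho^\gamma}{\gamma-1}.
\end{equation}
The basic existence problem is whether every datum of finite energy gives rise to a global weak solution whose energy does not exceed the initial one.

Two routes have been followed so far. The first one goes through the nonlinear Schr\"odinger equation. Antonelli and Marcati \cite{AM1,AM2} built global weak solutions of finite energy for data of the form $\rho_0=|\psi_0|^2$, $m_0=\hbar\,{\rm Im}(\bar\psi_0\nabla\psi_0)$ with $\psi_0\in H^1$. In one dimension, this is no restriction \cite{AMZ1}. In higher dimension, it forces the velocity to be irrotational outside vacuum, with quantized circulation, and the results of \cite{AMZ2} concern data which can be lifted to a wave function. For rotational flows, smooth solutions are known to exist locally in time and away from vacuum \cite{BDD,A}.

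The second route treats (\ref{EK}) as a fluid system. Compactness arguments give global dissipative or energy-variational solutions \cite{BGL,BFH,ELS}, which satisfy the momentum equation only up to a defect. The convex integration method of De Lellis and Sz\'ekelyhidi \cite{DLS} gives true weak solutions. Donatelli, Feireisl and Marcati \cite{DFM} applied it to Korteweg fluids and found global weak solutions for regular data. However, the energy of these solutions may jump upwards at $t=0$, unless the initial momentum is specially chosen. For $\hbar=0$ and $\gamma\leq1+2/d$, Chen, Vasseur and Yu \cite{CVY} obtained the energy inequality for a dense set of data, as Sz\'ekelyhidi and Wiedemann \cite{SW} had done for incompressible flows. To our knowledge, the problem for a prescribed datum has remained open, with or without capillarity.

We solve it in each of the following cases:
\begin{itemize}
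\item[(A)] $\hbar\geq0$, $d\geq 2$ and $1<\gamma\leq1+2/d$;
\item[(B)] $\hbar>0$, and either $d=2$ and $\gamma>2$, or $d=3$ and $5/3<\gamma\leq2$.
\end{itemize}
{\it Every datum of finite energy is then the initial value of a global weak solution of (\ref{EK}) with nonincreasing energy} (Theorem \ref{main}).

In section \ref{sec2}, we use the additional unknown $w=\sqrt{\kappa(\rho)/\rho}\,\nabla\rho$ of \cite{BDD} in the way Noble and Vila \cite{NV} did to prove the entropy stability of difference schemes. Their point is that the energy is a convex function of $(\rho,\rho u,\rho w)$, while capillarity becomes a skew symmetric term of second order. In the quantum case, $\rho w$ is linear in $\rho$ and the momentum flux is convex too. Hence solutions with a nonnegative defect, which we call relaxed solutions, can be averaged.

Section \ref{sec3} contains the main new argument. If a relaxed solution has lost energy at some time, one can restart it there and keep the lost energy in reserve. Restarting is a known device for dissipative solutions, see \cite{BFH,FJL}. We restart along a sequence of times tending to $0$ and average the results, so that some reserve is available at every positive time while the datum is unchanged. This is immediate in case (A). In case (B), averaging has an energy cost which could exceed the reserve, and we control this cost by two estimates involving $w$.

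In section \ref{sec4}, we spend the reserve, first to regularize the relaxed solution and then to remove its defect by convex integration. This last step follows \cite{DLS,CVY}, and we include its proof. We end with the existence theorem and its application to gas dynamics.

\section{\label{sec2}Relaxed solutions of the extended system}

In this section, we define relaxed solutions, prove that they exist and describe the operations that preserve them. The mass $M=\int\rho>0$ is fixed. Integrals without a domain are over $\T$, and $\|\cdot\|_p$ is the norm of $L^p(\T)$.

\subsection{Extended formulation and convexity}

Set $n=\rho w=\frac\hbar2\nabla\rho$. The system (\ref{EK}) is equivalent to the linear equations
\begin{equation}\label{lin}
\partial_t\rho+\dv m=0,\quad \partial_tm+\dv S=\frac\hbar2\nabla\dv n,\quad \partial_tn=-\frac\hbar2\nabla\dv m,
\end{equation}
the third of which follows from the first, together with the relation $S=Q(U)$. The flux and the energy are
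\[
Q(U)=\frac{m\otimes m+n\otimes n}{\rho}+P(\rho)\Id,\qquad \En(U)=\int\frac{|m|^2+|n|^2}{2\rho}+F(\rho).
\]
A {\it state} is a pair $U=(\rho,m)$ of mass $M$ and finite energy, with $\rho\geq 0$ and $\rho,m,n\in L^1$. It is understood that $m$, $n$ and the quotients above vanish where $\rho=0$. A bound on $\En$ gives a bound on $(\rho,m,n)$ in $L^\gamma\times L^q\times L^q$, with $q=2\gamma/(\gamma+1)>1$, and weak convergence of states refers to this space.

For each $\xi\in\mathbb{R}^d$, the function $\xi\cdot Q\xi$ is convex and lower semicontinuous in $(\rho,m,n)$. Likewise, each of the three terms of $\En$ is convex and weakly lower semicontinuous. We denote the capillary one by
\[
\mathcal{I}(\rho)=\int\frac{|n|^2}{2\rho}=\frac{\hbar^2}{2}\|\nabla\sqrt\rho\|_2^2.
\]

\begin{definition}
A relaxed solution on a time interval is a pair $V=(U,S)$ with the following properties. The map $t\mapsto U(t)$ is a weakly continuous curve of states with bounded energy. The map $t\mapsto S(t)$ is bounded and weakly-$*$ measurable, with values in the symmetric matrix valued measures on $\T$. The equations (\ref{lin}) hold in the sense of distributions, and $S\geq Q(U)$ for almost all $t$. If $S=Q(U)$, then $U$ is called a weak solution of (\ref{EK}).
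\end{definition}

The defect $S-Q(U)$ will eventually be produced by oscillations of the velocity. We therefore count it as kinetic energy and define the {\it total energy}
\begin{equation}\label{Psi}
\Psi_V=\En(U)+\frac12\int\tr\big(S-Q(U)\big)=\frac12\int\tr S-c\int F(\rho),
\end{equation}
where $c=d(\gamma-1)/2-1$. In case (A), one has $c\leq0$ and $\Psi_V$ is convex in $V$. In case (B), one has $c>0$ and this convexity is lost.

We record three elementary facts.
\begin{itemize}
\item[(i)] Relaxed solutions on adjacent intervals can be glued if their states agree at the common time. Finite or countable convex combinations of relaxed solutions with uniformly bounded total energy are relaxed solutions.
\item[(ii)] If $\Psi_V\leq E$ almost everywhere, then $\En(U(t))\leq E$ for all $t$. Moreover $S$ is bounded, and $U$ is Lipschitz in a negative Sobolev space, with bounds depending only on $E$.
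\item[(iii)] In case (B), $H^1$ is compactly embedded in $L^{2\gamma}$. Hence the densities in (ii) stay in a fixed compact subset of $L^\gamma$, and are equicontinuous in time with values in $L^\gamma$.
\end{itemize}
Inequalities involving $S$ or $\Psi_V$ are always meant for almost all $t$.

\subsection{Existence of relaxed solutions}

The next result is of a standard type, compare \cite{BFH,ELS}.

\begin{proposition}\label{exist}
Any sequence of relaxed solutions on a fixed interval with $\Psi\leq E$ has a subsequence which converges to a relaxed solution with $\Psi\leq E$. The convergence is weak and locally uniform in time for $U$, and weak-$*$ for $S$. Furthermore, every state $U_0$ is the initial value of a relaxed solution on $[0,\infty)$ with $\Psi\leq\En(U_0)$.
\end{proposition}

\begin{proof}
The subsequence exists by (ii). The equations (\ref{lin}) are linear, and $S\geq Q(U)$ passes to the limit by convexity. The bound on $\Psi$ passes to the limit by convexity in case (A), and by (iii) in case (B).

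For the second statement, let $X_N$ be the space of vector fields which are trigonometric polynomials of degree at most $N$. Let $(\rho_0^N,m_0^N)=e^{\Delta/N}U_0$, and let $u_0^N$ be the orthogonal projection of $m_0^N/\rho_0^N$ on $X_N$ in $L^2(\rho_0^Ndx)$. By Jensen's inequality, $\En(\rho_0^N,\rho_0^Nu_0^N)\leq\En(U_0)$. We look for $u(t)\in X_N$ and $\rho(t)$, with these data, which satisfy the mass equation exactly and the momentum equation when tested against $X_N$.

If $X$ is the flow of $u$, then $\rho\circ X=\rho_0^N/\det\nabla X$. After the change of variables $x=X(y)$, the problem is an ordinary differential equation for $(X,u)$. Its right hand side is locally Lipschitz on the product of the set of $C^2$ diffeomorphisms with $X_N$. The local solution has a smooth positive density, and testing with $u$ shows that it conserves $\En$.

A nonzero element of $X_N$ is nonzero almost everywhere, and the densities of mass $M$ and bounded energy are relatively weakly compact in $L^\gamma$. Thus $\int\rho|u|^2\geq c_N\|u\|_2^2$ along the solution, for some $c_N>0$. So $u$ stays bounded in $X_N$ and the solution is global. Finally, we set $S=Q(\rho,\rho u)$ and let $N\to\infty$. Each Fourier coefficient of $(\rho,\rho u)$ is Lipschitz in time uniformly for large $N$, and the first part of the proof applies.
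\end{proof}

To {\it restart} $V$ at time $s$ will mean to keep it up to time $s$, and to continue it by a relaxed solution with $\Psi\leq\En(U(s))$.

\subsection{Averaging over moving frames}

Let $z$ be a standard Gaussian vector of $\mathbb{R}^d$ and let $\Ex$ denote the average in $z$. For $\ell\geq0$, we set
\[
\rho^z=\rho(\cdot-\ell z),\qquad \rho_\ell=\Ex\rho^z=e^{\ell^2\Delta/2}\rho,\qquad \delta_\ell(\rho)=\mathcal{I}(\rho)-\mathcal{I}(\rho_\ell)\geq0.
\]
The following construction smooths a relaxed solution without changing its datum.

\begin{proposition}\label{frames}
Let $V$ be a relaxed solution on $[t_0,t_1]$. Let $\ell\in C^2([t_0,t_1])$ satisfy $\ell(t_0)=0$, $\ell\geq0$ and $\ell''\geq0$. Then there is a relaxed solution $V^\ell=(U^\ell,S^\ell)$ with $U^\ell(t_0)=U(t_0)$ and density $\rho_{\ell(t)}$, such that
\begin{align}
&S^\ell\geq Q(U^\ell)+\ell\ell''\rho_\ell\,\Id,\qquad \int\tr S^\ell=\int\tr S+dM(\ell'^2+\ell\ell''),\label{fr1}\\
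&\En(U^\ell)\leq\En(U)+\frac{dM}{2}\ell'^2-\delta_\ell(\rho).\label{fr2}
\end{align}
On the set where $\ell>0$, all the space derivatives of $U^\ell$ are continuous and those of $S^\ell$ are locally bounded.
\end{proposition}

\begin{proof}
Define
\begin{align*}
m^z&=(m+\ell'\rho z)(t,x-\ell z),\\
S^z&=\big(S+\ell'(m\otimes z+z\otimes m)+\ell'^2\rho\,z\otimes z\big)(t,x-\ell z).
\end{align*}
Then $S^z-Q(\rho^z,m^z)$ is a translate of $S-Q(U)$. Moreover, $(\rho^z,m^z,S^z)$ solves (\ref{lin}) with the additional force $\ell''\rho^zz$ in the momentum equation. Gaussian integration by parts gives $\Ex(\rho^zz)=-\ell\nabla\rho_\ell$. Therefore
\[
U^\ell=\Ex(\rho^z,m^z),\qquad S^\ell=\Ex S^z+\ell\ell''\rho_\ell\,\Id
\]
solve (\ref{lin}). The relations (\ref{fr1}) and (\ref{fr2}) follow from Jensen's inequality, $\Ex z=0$ and $\Ex|z|^2=d$. For $\ell>0$, all the averages are convolutions with smooth kernels, which gives the regularity.
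\end{proof}

\section{\label{sec3}Persistence of energy gaps}

In this section, we turn losses of energy at a sequence of times into a reserve available at all times. We fix a state $U_0$ and set $E_0=\En(U_0)$. A relaxed solution is {\it admissible} if $U(0)=U_0$ and $\Psi_V\leq E_0$. The {\it gap} of a relaxed solution is
\[
D_V(t)=E_0-\En(U(t)).
\]
It is concave in $V$, and nonnegative if $V$ is admissible. We say that $V$ is {\it $E$-strict} on $[0,\tau]$ if $\Psi_V\leq E-\nu$ for some function $\nu$ which is nondecreasing and positive on $(0,\tau)$.

\subsection{Soft pressure laws}

We begin with the case where the total energy is convex.

\begin{proposition}\label{soft}
Assume (A). Let $V^*$ be admissible on $[0,\infty)$, and suppose that $D_{V^*}(s_j)>0$ for a sequence $s_j\downarrow0$. Then $U_0$ is the initial value of an $E_0$-strict relaxed solution on some interval $[0,\tau]$, $\tau>0$.
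\end{proposition}

\begin{proof}
Let $V_j$ be obtained by restarting $V^*$ at $s_j$, and let $V=\sum_{j\geq1}2^{-j}V_j$. By convexity,
\[
\Psi_V(t)\leq E_0-\sum_{s_j<t}2^{-j}D_{V^*}(s_j),
\]
and the last sum is nondecreasing and positive for $t>0$.
\end{proof}

\subsection{Two estimates based on the additional unknown}

In the rest of this section we assume (B). The letter $C$ denotes constants depending only on $d,\gamma,\hbar$ and $U_0$. Averaging now has a cost, which is measured by
\[
F(\rho|\rho')=F(\rho)-F(\rho')-F'(\rho')(\rho-\rho').
\]
By homogeneity,
\begin{equation}\label{equiv}
C^{-1}\big(\rho^{\gamma/2}-\rho'^{\,\gamma/2}\big)^2\leq F(\rho|\rho')\leq C\big(\rho^{\gamma/2}-\rho'^{\,\gamma/2}\big)^2.
\end{equation}
The first estimate shows that two densities cannot separate unless the average of the two solutions has a gap. It relies on the classical formula for the derivative of the Boltzmann entropy along a continuity equation.

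\begin{lemma}\label{hell}
Let $V,V^*$ be admissible on $[0,t]$, with the same state at a time $s\leq t$. Then
\[
\big\|\sqrt{\rho(t)}-\sqrt{\rho^*(t)}\big\|_2^2\leq\frac{16}{\hbar}\int_s^tD_{(V+V^*)/2}(t')\,dt'.
\]
\end{lemma}

\begin{proof}
Set $H(U)=\int\rho\log\rho$ and $K(U)=\int m\cdot n/\rho$. Every relaxed solution satisfies
\begin{equation}\label{chain}
H(U(t))-H(U(s))=\frac2\hbar\int_s^tK(U(t'))\,dt'.
\end{equation}
Indeed, for fixed $\ell>0$, this holds for $(\rho_\ell,m_\ell)=e^{\ell^2\Delta/2}U$ by the mass equation. As $\ell\to0$, $m_\ell/\sqrt{\rho_\ell}$ tends to $m/\sqrt\rho$ almost everywhere on $\{\rho>0\}$, and its $L^2$ norm is at most that of $m/\sqrt\rho$. Hence it converges in $L^2$. The same is true for $n$, and (\ref{chain}) follows by dominated convergence in time.

For a functional $G$, write $[G]=\frac12G(U)+\frac12G(U^*)-G(\frac{U+U^*}{2})$. The functional
\[
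\En-K=\int\frac{|m-n|^2}{2\rho}+F(\rho)
\]
is convex, so that $[K]\leq[\En]\leq D_{(V+V^*)/2}$. On the other hand, $(\rho\log\rho)''=1/\rho$ gives
\[
[H]\geq\int\frac{(\rho-\rho^*)^2}{8\max(\rho,\rho^*)}\geq\frac18\|\sqrt\rho-\sqrt{\rho^*}\|_2^2.
\]
We conclude by applying (\ref{chain}) to $V$, $V^*$ and their average.
\end{proof}

To pass from this distance to $\int F(\rho|\rho^*)$, we need to control large densities. The second estimate does so in terms of the capillary energy released by smoothing.

\begin{lemma}\label{static}
For each $\eta\in(0,1]$, there are $\varepsilon_\eta\in(0,1]$ and $C_\eta$ with the following property. Let each of $\rho,\rho'$ be a translate of the density, at a time in $[0,\varepsilon_\eta]$, of an admissible relaxed solution. Let $0<\ell\leq\varepsilon_\eta$ and $\delta=\max(\delta_\ell(\rho),\delta_\ell(\rho'))$. Then
\[
\int F(\rho|\rho')\leq\Big(C_\eta+C\eta\frac{\sqrt\delta}{\ell}\Big)\|\sqrt\rho-\sqrt{\rho'}\|_2^2+C\ell\delta.
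\]
\end{lemma}

\begin{proof}
We first show that $\sqrt\rho=b+r$ with
\begin{equation}\label{split}
\|b\|_\infty^{2\gamma-2}\leq C_\eta+\eta\frac{\sqrt\delta}{\ell},\qquad \int|r|^{2\gamma}\leq C\ell\delta.
\end{equation}
This claim is invariant under translation, so we may suppose that $\rho$ has not been translated. Let $a(\sigma)=(e^{\sigma\Delta}\rho)^{1/2}$, so that $\partial_\sigma a=\Delta a+|\nabla a|^2/a$. We use two known facts, valid for smooth positive functions on the torus \cite{GST,JM}:
\[
\frac{d}{d\sigma}\|\nabla a\|_2^2=-2\|a\nabla^2\log a\|_2^2,\qquad
\|\nabla^2a\|_2+\Big\|\frac{|\nabla a|^2}{a}\Big\|_2\leq C\|a\nabla^2\log a\|_2.
\]
(The inequality is obtained by expanding $\int\dv(|\nabla a|^2\nabla a/a)=0$.) They give
\[
\int_0^{\ell^2/2}\|\partial_\sigma a\|_2^2+\|\nabla^2a\|_2^2\,d\sigma\leq C\delta.
\]
Choose $\sigma_*\in(0,\ell^2/2)$ such that $b=a(\sigma_*)$ satisfies $\|\nabla^2b\|_2^2\leq C\delta/\ell^2$, and set $r=\sqrt\rho-b$. Then $\|r\|_2^2\leq C\ell^2\delta$ and
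\[
\|\nabla r\|_2^2\leq2\int_0^{\sigma_*}\|\partial_\sigma a\|_2\,\|\Delta(a-b)\|_2\,d\sigma\leq C\delta.
\]
In case (B), $H^1\subset L^{4\gamma-2}$. Since $\delta\leq E_0$, we find
\[
\int|r|^{2\gamma}\leq\|r\|_2\|r\|_{4\gamma-2}^{2\gamma-1}\leq C\ell\delta^\gamma\leq C\ell\delta.
\]

Next, $b$ is arbitrarily close to $\sqrt{\rho_0}$ in $H^1$ if $\varepsilon_\eta$ is small. To see this, take admissible solutions $V_j$ and let $t_j,\sigma_j\to0$. By (ii), the states $e^{\sigma_j\Delta}U_j(t_j)$ tend weakly to $U_0$, and their energy is at most $\En(U_0)$. Each of the three terms of $\En$ is lower semicontinuous, so each of them converges. The convergence of $\mathcal{I}$ gives the strong convergence in $H^1$ of the square roots of the densities.

Let $p=\max(2,2\gamma-2)$. One has $\|f\|_\infty^p\leq C\|f\|_{H^1}^{p-1}\|f\|_{H^2}$. For $d=3$, where $p=2$, this is Agmon's inequality. For $d=2$, it follows from $H^{1+1/p}\subset L^\infty$. We apply it to $f=b-b_0$, where $b_0$ is a fixed smooth function close to $\sqrt{\rho_0}$ in $H^1$. Since $\|f\|_{H^1}$ is as small as we wish, (\ref{split}) follows.

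Decompose $\sqrt{\rho'}=b'+r'$ in the same way, and set $B=\max(\|b\|_\infty,\|b'\|_\infty)$. Where $\sqrt\rho+\sqrt{\rho'}>4B$, one has $\sqrt\rho+\sqrt{\rho'}\leq2(|r|+|r'|)$. Thus (\ref{equiv}) gives, at every point,
\[
F(\rho|\rho')\leq CB^{2\gamma-2}(\sqrt\rho-\sqrt{\rho'})^2+C(|r|+|r'|)^{2\gamma},
\]
and it remains to integrate.
\end{proof}

\subsection{Stiff pressure laws}

We fix an admissible relaxed solution $V^*$ on $[0,\infty)$, and replace the concave part of (\ref{Psi}) by its tangent at $\rho^*$. That is, we set $\Phi_V=\int F(\rho|\rho^*)$ and define the {\it reserve}
\begin{align}
\mu_V&=E_0-\Psi_V-c\,\Phi_V\nonumber\\
&=E_0-\frac12\int\tr S+c\int\big(F(\rho^*)+F'(\rho^*)(\rho-\rho^*)\big).\label{mu}
\end{align}
It is affine in $V$. Moreover $\mu_{V^*}\geq0$ and $\Psi_V\leq E_0-\mu_V$.

\begin{proposition}\label{persist}Assume (B). There is $\tau>0$, depending only on $d,\gamma,\hbar$ and $U_0$, with the following property. If $0<s<\tau$ and $D_{V^*}(s)>0$, then there is a relaxed solution $W$ on $[0,\tau]$, equal to $V^*$ on $[0,s]$, such that $\mu_W$ is bounded below by a positive constant on $(s,\tau)$.
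\end{proposition}

\begin{proof}
The time $\tau\leq1$ will be chosen small. No constant below depends on $\tau$, $s$ or $D_{V^*}(s)$. For $s\leq t\leq\tau$, let $\Cl_t$ be the convex set of relaxed solutions on $[0,t]$ which are equal to $V^*$ on $[0,s]$ and satisfy $\mu\geq0$. These solutions are admissible.

We divide time according to the largest gap that can be reached. For $k\geq0$, set
\[
g_k=8^kD_{V^*}(s),\qquad T_k=\inf\{t\in[s,\tau):\ D_V(t)\geq g_k\text{ for some }V\in\Cl_t\},
\]
with $T_k=\tau$ if the set is empty. The sequence $T_k$ is nondecreasing, $T_0=s$, and $T_k=\tau$ as soon as $g_k>E_0$. If $T_k<\tau$, there is $V_k\in\Cl_{T_k}$ with $D_{V_k}(T_k)\geq g_k$. This follows from Proposition \ref{exist}, fact (ii), formula (\ref{mu}) and the lower semicontinuity of $\En$. Let $I_k=[T_k,T_{k+1})$, which may be empty, and let $g(t)=g_k$ on $I_k$. By construction,
\begin{equation}\label{maxgap}
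D_V(t)\leq8g(t)\qquad\text{for all }t\in[s,\tau)\text{ and }V\in\Cl_t.
\end{equation}

By (\ref{equiv}), we can fix $C_0\geq4c$ such that
\begin{equation}\label{triangle}
cF(\rho'|\rho^*)\leq C_0\big(F(\rho'|\rho)+F(\rho|\rho^*)\big)\qquad\text{for all }\rho,\rho',\rho^*\geq0.
\end{equation}
Define
\[
\omega(t)=\sup\{\Phi_V(t'):\ s\leq t'\leq t,\ V\in\Cl_{t'}\}.
\]
This function is nondecreasing and vanishes at $s$. It is continuous by (iii), because the classes $\Cl_t$ are stable under restriction. Let $T\in(s,\tau]$ be the largest time such that
\begin{equation}\label{boot}
C_0\,\omega\leq g\quad\text{on }[s,T).
\end{equation}
We shall prove that $C_0\omega\leq g/2$ on $[s,T)$.

\medskip\noindent
{\it Step 1: solutions with a reserve.} We claim that for each $k$ with $T_k<T$, there is $W_k\in\Cl_{\min(T_{k+1},T)}$ such that
\begin{equation}\label{reserve}
\mu_{W_k}\geq2^{j-k-2}g_j\quad\text{on }I_j\cap[s,T),\qquad 0\leq j\leq k.
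\end{equation}
Set $W_{-1}=V^*$. Given $W_{k-1}$, let $W_k=\frac12(W_{k-1}+V_k)$ on $[0,T_k]$, and restart it at $T_k$. For $j<k$, (\ref{reserve}) follows by induction. The gap of $W_k$ at $T_k$ is at least $g_k/2$, so that
\[
\mu_{W_k}\geq g_k/2-c\,\Phi_{W_k}\quad\text{after }T_k.
\]
For $t\in I_k\cap[s,T)$, as long as $W_k\in\Cl_t$, (\ref{boot}) gives $c\,\Phi_{W_k}(t)\leq g_k/4$. Since $\Phi_{W_k}$ is continuous, this bound holds on the whole of $I_k\cap[s,T)$. The claim follows.

\medskip\noindent
{\it Step 2: regularity of the densities.} Let $V\in\Cl_t$ with $t<T$, and let $i$ be such that $T_i<t$. For $t'\geq T_i$, set
\[
\ell(t')=\Big(\frac{2g_i}{dM}\Big)^{1/2}(t'-T_i),\qquad h(t')=2^{j-i}g_j\quad\text{if }t'\in I_j.
\]
We claim that, if $\tau$ is small,
\begin{equation}\label{reg}
\delta_{\ell(t')}(\rho(t'))\leq257\,h(t')\qquad\text{for }T_i\leq t'\leq t.
\end{equation}
The reason is that smoothing $V$ would otherwise create a gap too large for (\ref{maxgap}).

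Let $V^\ell$ be equal to $V$ up to time $T_i$, and be given by Proposition \ref{frames} afterwards. Set $\Xi=\Ex\int F(\rho^z|\rho)$. This function of time is continuous and vanishes at $T_i$. We use (\ref{fr1}), (\ref{mu}) and $\int F(\rho^z)=\int F(\rho)$, and then (\ref{triangle}) and (\ref{boot}), to get on $(T_i,t)$
\begin{equation}\label{cost}
\mu_{V^\ell}=\mu_V-g_i-c\,\Ex\int\big(F(\rho^z|\rho^*)-F(\rho|\rho^*)\big)\geq-2h-C_0\Xi.
\end{equation}

Suppose that $C_0\Xi\leq2h$ on $[T_i,t']$ for some $t'\leq t$, and let $k$ be such that $t'\in I_k$. Consider
\[
Z=\theta V^\ell+(1-\theta)W_k,\qquad\theta=2^{i-k-5}.
\]
Clearly $\mu_Z\geq0$ before $T_i$. On $I_j\cap[T_i,t']$, with $i\leq j\leq k$, the bounds (\ref{reserve}) and (\ref{cost}) give
\[
\mu_Z\geq2^{j-k-3}g_j-4\theta\,2^{j-i}g_j=0.
\]
Thus $Z\in\Cl_{t'}$. By (\ref{maxgap}), the concavity of the gap and (\ref{fr2}),
\[
8g_k\geq D_Z(t')\geq\theta D_{V^\ell}(t')\geq\theta\big(\delta_{\ell(t')}(\rho(t'))-g_i\big).
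\]
This proves (\ref{reg}) at time $t'$.

Note that $\ell\leq C\tau\sqrt{g_i}$, that $g_i\leq\min(h,E_0)$ and that $\|\sqrt{\rho^z}-\sqrt\rho\|_2\leq C\ell|z|$. For small $\tau$, Lemma \ref{static} with $\eta=1$ yields, at time $t'$,
\[
\Xi\leq C\big(\ell^2+\ell\sqrt h+\ell h\big)\leq C\tau h.
\]
Hence $C_0\Xi(t')\leq h(t')$ if $\tau$ is small. Since $\Xi$ is continuous and $h$ is positive and nondecreasing, the assumption $C_0\Xi\leq2h$ holds on the whole of $[T_i,t]$. So does (\ref{reg}).

\medskip\noindent
{\it Step 3: improvement of (\ref{boot}).} Let $V\in\Cl_t$ with $t\in I_k\cap(s,T)$, and set $A=\|\sqrt{\rho(t)}-\sqrt{\rho^*(t)}\|_2^2$. Since $(V+V^*)/2\in\Cl_t$, Lemma \ref{hell} and (\ref{maxgap}) give
\[
A\leq C\sum_{j\leq k}g_j(t-T_j)\leq C\tau g_k.
\]
Choose $i\leq k$ which maximizes $2^{k-i}g_i(t-T_i)$. Then $T_i<t$ and
\[
A\leq C\,2^{k-i}g_i(t-T_i).
\]
We apply Step 2 with this $i$ to both $V$ and $V^*$. With $\ell=\ell(t)$, the number $\delta=\max(\delta_\ell(\rho(t)),\delta_\ell(\rho^*(t)))$ is at most $257\cdot2^{k-i}g_k$. Since $8^{k-i}g_i=g_k\leq E_0$, we obtain
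\[
\frac{\sqrt\delta}{\ell}A\leq C\sqrt{8^{k-i}g_i\,g_k}=Cg_k,\qquad
\ell\delta\leq C\tau\sqrt{4^{k-i}g_i}\;g_k\leq C\tau g_k.
\]
If $\tau$ is small compared with $\varepsilon_\eta$, Lemma \ref{static} now gives
\[
\Phi_V(t)\leq C\big(C_\eta\tau+\eta+\tau\big)g(t).
\]
We choose first $\eta$ and then $\tau$ so that the right hand side is at most $g(t)/(2C_0)$.

Since $g$ is nondecreasing, we have proved that $C_0\omega\leq g/2$ on $[s,T)$. The continuity of $\omega$ then forces $T=\tau$. Let $k$ be the last index with $T_k<\tau$. By (\ref{reserve}), $W=W_k$ satisfies $\mu_W\geq2^{-k-2}g_0$ on $(s,\tau)$.
\end{proof}

\begin{corollary}\label{stiff}
Proposition \ref{soft} also holds in case (B).
\end{corollary}

\begin{proof}
We may assume that $s_j<\tau$ for all $j$. Let $W^j$ be given by Proposition \ref{persist} with $s=s_j$, so that $\mu_{W^j}\geq0$ before $s_j$ and $\mu_{W^j}\geq\nu_j>0$ on $(s_j,\tau)$. Since $\mu$ is affine, $V=\sum_{j\geq1}2^{-j}W^j$ satisfies
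\[
E_0-\Psi_V(t)\geq\mu_V(t)\geq\sum_{s_j<t}2^{-j}\nu_j.
\]
Hence $V$ is $E_0$-strict.
\end{proof}

\section{\label{sec4}Construction of weak solutions}

In this section, we convert strict relaxed solutions into weak solutions and prove the existence theorem. We assume (A) or (B).

\subsection{Regularization}

A relaxed solution on $[0,\tau)$ is called {\it regular} if, on $(0,\tau)\times\T$, the functions $\rho,\nabla\rho,m,S$ are continuous, $\rho>0$ and the matrix $R=S-Q(U)$ is positive definite.

\begin{proposition}\label{smooth}
Let $V$ be $E$-strict on $[0,\tau]$, with $\tau\leq1$. Then there is a regular relaxed solution on $[0,\tau)$ with the same initial state and with $\Psi=E$ on $(0,\tau)$.
\end{proposition}

\begin{proof}
Replacing $\nu(t)$ by $\int_0^t\nu$, we may assume that $\nu$ is continuous. We apply Proposition \ref{frames} with $\ell(0)=\ell'(0)=0$, and with $\ell''$ continuous, nondecreasing and positive for $t>0$. Then $\ell,\ell'\leq\ell''$ and
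\[
\Psi_{V^\ell}\leq\Psi_V+dM(\ell'')^2+c\int\big(F(\rho)-F(\rho_\ell)\big).
\]
In case (A), the last term is nonpositive. In case (B), it tends to $0$ with $\ell$, uniformly in time, by (iii). So we can take $\ell''$ small enough to have $\Psi_{V^\ell}\leq E-\nu/2$.

We rename $V^\ell$ as $V$. There are now a continuous matrix field $A$ and a continuous function $k$ such that, for $0<t<\tau$,
\[
S\geq A>Q(U),\qquad\frac12\int\tr S\leq k<E+c\int F(\rho).
\]
Only the continuity of $S$ in time is missing. Let $(\phi_j)$ be a locally finite smooth partition of unity of $(0,\tau)$, with compact supports. Let $\zeta_j\geq 0$ be an even mollifier supported in $[-\varepsilon_j,\varepsilon_j]$. Let $K_j$ be the function supported in the same interval whose second derivative is the Dirac mass at $0$ minus $\zeta_j$, so that $|K_j'|\leq1$. With convolutions in time, set $B=\sum_jK_j*(\phi_jS)$ and
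\begin{align*}
&\tilde\rho=\rho-\dv\dv B,\qquad\tilde m=m+\partial_t\dv B,\\
&\tilde S=\sum_j\zeta_j*(\phi_jS)+\frac{\hbar^2}{4}\Delta(\tilde\rho-\rho)\,\Id.
\end{align*}
Since $\partial_t^2B=S-\sum_j\zeta_j*(\phi_jS)$, these functions solve (\ref{lin}). They are continuous, as are their space derivatives.

The $j$-th term of $B$, and its first time derivative, are $O(\varepsilon_j)$ in $C^4(\T)$. Moreover, $\zeta_j*(\phi_jS)\geq\zeta_j*(\phi_jA)$ and $\frac12\int\tr\zeta_j*(\phi_jS)\leq\zeta_j*(\phi_jk)$, and these bounds tend uniformly to $\phi_jA$ and $\phi_jk$ as $\varepsilon_j\to0$. Hence, if each $\varepsilon_j$ is small enough, then $\tilde\rho>0$, $\tilde S>Q(\tilde U)$ and $\Psi_{\tilde V}<E$ for $0<t<\tau$, and $\tilde U-U$ tends to $0$ uniformly as $t\to0$. Finally, we add $\frac2d(E-\Psi_{\tilde V}(t))\Id$ to $\tilde S$, which does not affect (\ref{lin}).
\end{proof}

\subsection{Removal of the defect}

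From now on the density is kept fixed, so that pressure and capillarity play no further role. We add to the momentum localized plane waves, in the manner of \cite{DLS,CVY}.

\begin{lemma}\label{step}
Let $(\rho,m,S)$ be regular, let $\varepsilon>0$ and set $\beta=2^{-d-6}/d$. Then there is a regular relaxed solution $(\rho,m',S')$, with defect $R'$, such that $m'-m=\Delta Y$ with $|Y|\leq\varepsilon t$, and such that for all $t\in(0,\tau)$
\[
|m'-m|^2\leq\rho\tr R,\qquad\int\tr S'=\int\tr S,\qquad\int\tr R'\leq(1-\beta)\int\tr R.
\]
\end{lemma}

\begin{proof}
At a given point of $(0,\tau)\times\T$, let $v=m/\rho$. Let $b$ be an eigenvector of $R$ for its largest eigenvalue $\lambda$, with $|b|^2=\rho\lambda/3$. In a neighborhood of this point, the constant vectors $b$ and $v$ satisfy
\begin{equation}\label{local}
b\otimes b\leq\frac\rho2R,\qquad|b|^2\geq\frac{\rho}{4d}\tr R,\qquad2|b|\,\Big|v-\frac m\rho\Big|\,\Id\leq\beta R.
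\end{equation}
We take a locally finite smooth partition of unity $(\chi_i)$ of $(0,\tau)\times\T$, with small compact supports, such that (\ref{local}) holds on the support of $\chi_i$ for some $b_i,v_i$. By partitioning first time and then space along grids, we can ensure that each point lies in at most $2^{d+1}$ supports. Thus $\sum\chi_i^2\geq2^{-d-1}$.

Since $d\geq2$, there is a unit vector $\xi_i\perp b_i$. In local coordinates, set
\begin{align*}
&\vartheta_i=N_i\,\xi_i\cdot(x-tv_i),\qquad
Y_i=N_i^{-3}\big(b_i\,\xi_i\cdot\nabla-\xi_i\,b_i\cdot\nabla\big)(\chi_i\cos\vartheta_i),\\
&m_i=\Delta Y_i,\qquad S_i=m_i\otimes v_i+v_i\otimes m_i-(\partial_t+v_i\cdot\nabla)(\nabla Y_i+\nabla Y_i^T).
\end{align*}
One has $\dv Y_i=0$, hence $\dv m_i=0$, $\partial_tm_i+\dv S_i=0$ and $\int\tr S_i=0$. As $N_i\to\infty$, one has $m_i=\chi_ib_i\sin\vartheta_i+O(1/N_i)$. The last term of $S_i$ is $O(1/N_i)$, because $\partial_t+v_i\cdot\nabla$ annihilates $\vartheta_i$.

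Let $Y=\sum Y_i$, $m'=m+\sum m_i$, $S'=S+\sum S_i$ and $p=\sum\chi_ib_i\sin\vartheta_i$. By convexity and (\ref{local}),
\[
p\otimes p\leq\sum\chi_i\,b_i\otimes b_i\leq\frac\rho2R.
\]
If the $N_i$ are large enough, the last bound in (\ref{local}) gives
\begin{equation}\label{newR}
-2\beta R\leq R'-R+\frac{p\otimes p}{\rho}\leq2\beta R.
\end{equation}
In particular, $R'\geq(1/2-2\beta)R>0$. The bounds on $Y$ and on $m'-m$ also hold for large $N_i$.

For a continuous function $f$ with compact support, $\int f(t,x)e^{\sqrt{-1}N\xi_i\cdot x}dx$ tends to $0$ as $N\to\infty$, uniformly in $t$. Choosing the $N_i$ one after the other, we can therefore achieve, for all $t$,
\[
\int\frac{|p|^2}{\rho}\geq\frac12\sum_i\int\chi_i^2\frac{|b_i|^2}{\rho}-\beta\int\tr R\geq3\beta\int\tr R.
\]
Together with (\ref{newR}), this gives the last estimate of the lemma.
\end{proof}

\begin{proposition}\label{convint}
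Let $V$ be $E$-strict on $[0,\tau]$, with $\tau\leq1$. Then there is a weak solution on $[0,\tau)$ with the same initial state, whose energy equals $E$ for all $t\in(0,\tau)$.
\end{proposition}

\begin{proof}
We start from the regular solution $(\rho,m_0,S_0)$ of Proposition \ref{smooth} and apply Lemma \ref{step} repeatedly, with $\varepsilon=2^{-j}$ at the $j$-th step. We obtain relaxed solutions $(\rho,m_j,S_j)$ of total energy $E$ such that, for all $t\in(0,\tau)$,
\[
\int\frac{|m_{j+1}-m_j|^2}{\rho}\leq\int\tr R_j\leq2E(1-\beta)^j.
\]
Uniformly in $t$, the functions $m_j/\sqrt\rho$ converge in $L^2$ to a limit $m/\sqrt\rho$, and $R_j\to0$ in $L^1$. Hence $S_j\to Q(\rho,m)$ in $L^1$. So $(\rho,m)$ is a weak solution on $(0,\tau)$, with energy $E$ at each time. Finally, $m-m_0=\Delta Y$ with $|Y|\leq t$. Since the energy is bounded, $(\rho,m)(t)$ tends weakly to the initial state of $V$ as $t\to0$.
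\end{proof}

\subsection{Global existence and application to gas dynamics}

We can now put the pieces together.

\begin{theorem}\label{main}
Assume (A) or (B). Let $U_0=(\rho_0,m_0)$ have positive mass and finite energy (\ref{energy}). Then (\ref{EK}) has a weak solution on $[0,\infty)\times\T$ such that $U(0)=U_0$ and
\[
\En(U(t))\leq\En(U(s))\qquad\text{for all }0\leq s\leq t.
\]
It also has a global weak solution with the same datum such that $\En(U(t))\leq\En(U_0)$ for all $t$, with equality outside a countable set of times.
\end{theorem}

\begin{proof}
We first prove a local statement. {\it For every state $U_0$ and every $E\geq\En(U_0)$, there are $\tau>0$ and a weak solution on $[0,\tau]$, starting from $U_0$, whose energy equals $E$ on $(0,\tau]$.}

Let $V^*$ be given by Proposition \ref{exist}. If $E>\En(U_0)$, then $V^*$ is $E$-strict and Proposition \ref{convint} applies. Let $E=\En(U_0)$. If $D_{V^*}$ vanishes on an interval $[0,\tau]$, then (\ref{Psi}) and $\Psi_{V^*}\leq E$ force $S^*=Q(U^*)$ there, and $U^*$ is the required solution. Otherwise, $D_{V^*}(s_j)>0$ along a sequence $s_j\downarrow0$. Proposition \ref{soft} or Corollary \ref{stiff} then provides an $E$-strict relaxed solution starting from $U_0$, and Proposition \ref{convint} applies again.

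Now consider the weak solutions with datum $U_0$ and nonincreasing energy, defined on a closed interval $[0,T]$ or on $[0,\infty)$, and order them by extension. Every chain has an upper bound. Indeed, if its union is defined on $[0,T)$ with $T<\infty$, then it has a weak limit at $T$ by (ii), and the energy remains nonincreasing by lower semicontinuity. By Zorn's lemma, there is a maximal element. It is global, since otherwise the local statement, applied to its final state $U(T)$ with $E=\En(U(T))$, would extend it.

The second assertion is proved in the same way, by always extending with $E=\En(U_0)$. The exceptional set stays countable because each chain has a countable cofinal subset.
\end{proof}

\medskip\noindent
{\sc Remark.} The datum $\rho_0=1$, $m_0=u_0$ is allowed for any $u_0\in L^2$. If ${\rm curl}\,u_0\neq0$, it does not come from a wave function in $H^1$, and \cite{AM1,AM2} do not apply to it.

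\medskip
Setting $\hbar=0$, we extend the existence statement of \cite{CVY} from a dense set of data to all data.

\begin{corollary}
Let $d\geq2$ and $1<\gamma\leq1+2/d$. For every datum of finite energy on $\T$, the isentropic Euler equations have a global weak solution with nonincreasing energy. This includes the shallow water equations ($d=2$, $\gamma=2$), and monatomic and diatomic gases ($d=3$, $\gamma=5/3$ and $\gamma=7/5$).
\end{corollary}

\section{Concluding remarks}

We have shown that finite energy is the only condition needed on the data for the global existence of weak solutions of (\ref{EK}) which do not create energy. The additional unknown $w$ was used twice. It makes the class of relaxed solutions convex, and it controls the distance between two densities when the pressure is too stiff for the total energy to be convex.

The theorem concerns existence only. Our solutions satisfy the energy inequality in integrated form, and we claim neither a local energy inequality nor uniqueness. When convex integration is used, an irrotational datum need not give an irrotational solution.

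Some cases are not covered. In three dimensions, the range $2<\gamma<3$ is reached in \cite{AM1} for data given by a wave function, whereas Lemma \ref{static} stops at $\gamma=2$. Without capillarity, the range $\gamma>1+2/d$ is out of reach of our proof, since fact (iii) and Lemma \ref{hell} both require $\hbar>0$. We have not treated the whole space, where the regularization in time would require a control of the tails. Finally, for other capillary coefficients, $\rho w$ is no longer linear in $\rho$, and relaxed solutions cannot be averaged as they are here.

\begin{thebibliography}{AMZ2}

\bibitem[AM1]{AM1} P. Antonelli, P. Marcati, \textit{On the finite energy weak solutions to a system in quantum fluid dynamics}, Comm. Math. Phys. 287 (2009), 657--686.

\bibitem[AM2]{AM2} P. Antonelli, P. Marcati, \textit{The quantum hydrodynamics system in two space dimensions}, Arch. Ration. Mech. Anal. 203 (2012), 499--527.

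\bibitem[AMZ1]{AMZ1} P. Antonelli, P. Marcati, H. Zheng, \textit{Genuine hydrodynamic analysis to the 1-D QHD system: existence, dispersion and stability}, Comm. Math. Phys. 383 (2021), 2113--2161.

\bibitem[AMZ2]{AMZ2} P. Antonelli, P. Marcati, H. Zheng, \textit{An intrinsically hydrodynamic approach to multidimensional QHD systems}, Arch. Ration. Mech. Anal. 247 (2023).

\bibitem[A]{A} C. Audiard, \textit{On the time of existence of solutions of the Euler-Korteweg system}, arXiv:1906.01385.

\bibitem[BDD]{BDD} S. Benzoni-Gavage, R. Danchin, S. Descombes, \textit{On the well-posedness for the Euler-Korteweg model in several space dimensions}, Indiana Univ. Math. J. 56 (2007), 1499--1579.

\bibitem[BFH]{BFH} D. Breit, E. Feireisl, M. Hofmanov\'a, \textit{Solution semiflow to the isentropic Euler system}, Arch. Ration. Mech. Anal. 235 (2020), 167--194.

\bibitem[BGL]{BGL} D. Bresch, M. Gisclon, I. Lacroix-Violet, \textit{On Navier-Stokes-Korteweg and Euler-Korteweg systems: application to quantum fluids models}, Arch. Ration. Mech. Anal. 233 (2019), 975--1025.

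\bibitem[CVY]{CVY} R. M. Chen, A. F. Vasseur, C. Yu, \textit{Global ill-posedness for a dense set of initial data to the isentropic system of gas dynamics}, Adv. Math. 393 (2021), 108057.

\bibitem[DLS]{DLS} C. De Lellis, L. Sz\'ekelyhidi Jr., \textit{On admissibility criteria for weak solutions of the Euler equations}, Arch. Ration. Mech. Anal. 195 (2010), 225--260.

\bibitem[DFM]{DFM} D. Donatelli, E. Feireisl, P. Marcati, \textit{Well/ill posedness for the Euler-Korteweg-Poisson system and related problems}, Comm. Partial Differential Equations 40 (2015), 1314--1335.

\bibitem[ELS]{ELS} T. Eiter, R. Lasarzik, M. \'Sliwi\'nski, \textit{Existence and selection of solutions in the energy-variational framework with applications in fluid dynamics}, arXiv:2601.20455.

\bibitem[FJL]{FJL} E. Feireisl, A. J\"ungel, M. Luk\'a\v{c}ov\'a-Medvid'ov\'a, \textit{Maximal dissipation and well-posedness of the Euler system of gas dynamics}, preprint (2025).

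\bibitem[GST]{GST} U. Gianazza, G. Savar\'e, G. Toscani, \textit{The Wasserstein gradient flow of the Fisher information and the quantum drift-diffusion equation}, Arch. Ration. Mech. Anal. 194 (2009), 133--220.

\bibitem[JM]{JM} A. J\"ungel, D. Matthes, \textit{The Derrida-Lebowitz-Speer-Spohn equation: existence, nonuniqueness, and decay rates of the solutions}, SIAM J. Math. Anal. 39 (2008), 1996--2015.

\bibitem[NV]{NV} P. Noble, J.-P. Vila, \textit{Stability theory for difference approximations of Euler Korteweg equations and application to thin film flows}, arXiv:1304.3805.

\bibitem[SW]{SW} L. Sz\'ekelyhidi Jr., E. Wiedemann, \textit{Young measures generated by ideal incompressible fluid flows}, Arch. Ration. Mech. Anal. 206 (2012), 333--366.

\end{thebibliography}
\end{document}
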